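\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Adm}{\overline{\mathrm{Adm}}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Arc}{\operatorname{Arc}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\sm}{\smallsetminus}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tP}{\widetilde P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title{Fundamental groups of moduli spaces of admissible covers}
\author{Claude}
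\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite group $G$, we compute the fundamental group of the moduli stack of connected pointed admissible $G$-covers, provided that the target has large genus or that there are many branch points in a generating set of conjugacy classes. The answer is a finite abelian group independent of the genus and the branching: the complex bordism group $MU_3(BG)$ modulo lens spaces. In particular, compactified Hurwitz spaces with many branch points have finite fundamental group. This is a degree one counterpart of the Conway--Parker theorem. We deduce it from a Dehn--Lickorish theorem for finite covers: in the same range, genus zero included, the Dehn twists about curves with trivial monodromy generate a subgroup of index $|H_1(G)|\cdot|H_3(G)|$ in the equivariant mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

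Fix a finite group $G$. The stack $\Mbar^G_{g,n}$ of Jarvis--Kaufmann--Kimura \cite{JKK} classifies admissible $G$-covers
\[(E,\tilde p_1,\dots,\tilde p_n)\to (C,p_1,\dots,p_n)\]
of stable curves of genus $g$, with a chosen lift of each marked point. It is the disjoint union of substacks $\Mbar^G_{g,n}(\ell)$, where $\ell\in G^n$ lists the monodromies at the $\tilde p_i$. For abelian $G$, Chang-Lee--Kannan--Tosteson \cite{CKT} studied how its rational homology stabilizes under gluing maps. They asked what happens for general $G$, beginning with the connected components. We determine both $\pi_0$ and $\pi_1$ in a stable range, for all $G$.

Say that $(g,\ell)$ is \emph{$N$-rich} if $g\ge N$, or if $G$ is generated by the conjugacy classes which contain at least $N$ entries of $\ell$. For $x\in G$ of order $r$, let $L_x$ be the quotient of $S^3\subset\C^2$ by $\mu_r\subset SU(2)$. We give it the induced stable complex structure, and the $G$-bundle defined by $e^{2\pi i/r}\mapsto x$. Set
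\[\Pi(G):=MU_3(BG)\big/\big\langle\, [L_x] : x\in G\,\big\rangle .\]
This is a finite abelian group.

\begin{mainthm}\label{A}
There is an integer $N=N(G)$ with the following property. Suppose that $(g,\ell)$ is $N$-rich and that the locus of connected covers in $\Mbar^G_{g,n}(\ell)$ is nonempty. Then this locus has exactly $|H_2(G)|$ connected components, and each component $Z$ satisfies
\[\pi_1(Z)\cong\Pi(G).\]
\end{mainthm}

Here group homology is integral, and $\pi_1$ is the topological fundamental group of the stack. When $|H_1(G)|$ is odd, for instance when $G$ is perfect, we have
\begin{equation}\label{odd}
\Pi(G)\cong H_1(G)\oplus \operatorname{coker}\Big(\bigoplus_{x\in G}H_3(\langle x\rangle)\to H_3(G)\Big).
\end{equation}
Thus $Z$ is simply connected for $G=A_5$, while $\pi_1(Z)=\Z/2$ for $G=SL_2(\F_5)$. Without the richness hypothesis $\pi_1(Z)$ can be infinite for arbitrarily large $n$; see Example \ref{infinite}. Our proof does not give an explicit value of $N$.

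\subsection{Equivariant mapping class groups}
A \emph{$G$-surface} $S=(\Sigma,E)$ is a compact connected oriented surface with a principal $G$-bundle. Let $\Gamma(S)$ be the group of $G$-equivariant orientation-preserving diffeomorphisms of $E$ fixing the boundary pointwise, up to isotopy through such maps. Call a simple closed curve in $\Sigma$ \emph{null} if $E$ is trivial over it. The Dehn twist about a null curve lifts canonically to $\Gamma(S)$, and these twists generate a normal subgroup $K(S)$. Taking mapping tori defines a homomorphism $\mu\colon\Gamma(S)\to MU_3(BG)$.

We say that $S$ is \emph{full} if $E$ is connected. It is \emph{$N$-rich} if it is full and its genus and boundary monodromies are $N$-rich. Theorem \ref{A} rests on the following result.

\begin{mainthm}\label{B}
There is an integer $N=N(G)$ such that, for every $N$-rich $G$-surface $S$, the sequence
\[1\to K(S)\to\Gamma(S)\xrightarrow{\ \mu\ }MU_3(BG)\to 0\]
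is exact. In particular, $K(S)$ has index $|H_1(G)|\cdot|H_3(G)|$.
\end{mainthm}

The map $\mu$ is compatible with inclusions of $G$-surfaces. Consequently, gluing on a fixed admissible cover induces an isomorphism between the fundamental groups in Theorem \ref{A}, even when it changes the genus.

\subsection{Unpointed covers and Hurwitz spaces}
Forgetting the lifts gives the stack $\Adm^G_{g,n}$ of Abramovich--Corti--Vistoli \cite{ACV}. For $g=0$, its quotient by the symmetric group $\mathfrak S_n$ compactifies the classical Hurwitz space.

\begin{maincor}\label{C}
Let $Z'$ be a component of $\Adm^G_{g,n}$ or of $[\Adm^G_{g,n}/\mathfrak S_n]$ which parameterizes connected covers with $N(G)$-rich genus and monodromy. Then $Z'$ has finite fundamental group. So does every smooth projective variety birational to its coarse space.
\end{maincor}

The fundamental group is not always accounted for by automorphisms of covers.

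\begin{maincor}\label{D}
For every odd prime $p$ there is a $p$-group $G$ such that, for every component $Z$ in Theorem \ref{A}, the coarse space of $Z$ is not simply connected.
\end{maincor}

\subsection{Relation to other work}
The count of components in Theorem \ref{A} is a pointed form of theorems of Conway--Parker \cite{FV}, Dunfield--Thurston \cite{DT} and Samperton \cite{Sam}. The new content is the fundamental group. To our knowledge, even its finiteness was not known for general $G$.

For trivial $G$, Theorem \ref{B} is the Dehn--Lickorish theorem. Its closest model is Johnson's theorem \cite{Joh} that separating twists generate the kernel of the Johnson homomorphism. Generation of liftable braid groups by powers of half twists is known for simple covers, by Birman--Wajnryb \cite{BW} and Mulazzani--Piergallini \cite{MP}. Boggi--Pikaart \cite{BP} and Boggi \cite{Bog} proved that certain compactified level structures have trivial or finite fundamental group. Abelianizations of equivariant mapping class groups were computed for cyclic covers of prime degree by Sato \cite{Sato} and Zhong \cite{Zho}.

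Homological stability for spaces of smooth covers is known in the number of branch points \cite{EVW,LL,Ma} and in the genus \cite{Put}. In view of \cite{GRW}, one expects a bordism group to appear as the abelianization of $\Gamma(S)$ in large genus. Homological stability does not control the a priori nonabelian group $\Gamma(S)/K(S)$, and we do not use it. We do borrow several ideas from that subject: tethered subsurfaces with trivial monodromy \cite{Put}, disordered arcs \cite{HVW}, and the description of stable Hurwitz spaces by rack spaces, due to Ellenberg--Venkatesh--Westerland and Randal-Williams (see \cite{RW}). Our main external inputs are the group completion theorem \cite{MS} and a classification theorem of Fenn--Rourke--Sanderson \cite{FRS}.

\subsection{Summary of paper}
Section \ref{moduli} expresses $\pi_1(Z)$ as a quotient of $\Gamma(S)$, and Section \ref{bordism} constructs $\mu$. In Section \ref{arcs} we show that any sufficiently rich subsurface carries all of $\Gamma(S)/K(S)$. This reduces the problem to a limit of planar surfaces, which we treat in Section \ref{planar} using cobordism of colored links. The main theorems are proved in Section \ref{proofs}, and Section \ref{questions} lists some open problems.

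\section{Pointed admissible $G$-covers}\label{moduli}

All stacks are over $\C$, and $2g-2+n>0$. Throughout, $m:=|G|$.

\begin{defn}
An \emph{admissible $G$-cover} of a stable curve $(C,p_1,\dots,p_n)$ is a nodal curve $E$ with a $G$-action and an identification $E/G=C$. We require that the nodes of $E$ are the points over the nodes of $C$, that the action is free away from nodes and marked fibers, and that the stabilizer of a node acts on its two branches by mutually inverse characters. It is \emph{pointed} if a point $\tilde p_i$ over each $p_i$ is given.
\end{defn}

We use the following facts from \cite{ACV,JKK}. The stack $\Mbar^G_{g,n}$ is smooth, proper and Deligne--Mumford, and is finite \'etale over $\Adm^G_{g,n}$. The locus where $C$ is smooth is a proper \'etale cover of $\mathcal M_{g,n}$, and its complement is a normal crossings divisor. Each node of $C$ contributes a local coordinate $t$, which smooths the nodes above it by the equation $zw=t$.

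Let $S=(\Sigma,E)$ be a $G$-surface. A path from $p$ to $q$ has a \emph{transport} $E_p\to E_q$. If $\partial\Sigma\ne\emptyset$, then $\Gamma(S)$ is the subgroup of the mapping class group $\Mod(\Sigma)$ preserving the transport of every path with endpoints on $\partial\Sigma$. It has finite index, so it is finitely generated. Set
\[P(S):=\Gamma(S)/K(S).\]
An embedding of $G$-surfaces induces maps on $\Gamma$, $K$ and $P$, by extending by the identity. For a simple closed curve $\gamma\subset\Sigma$, let $\tau_\gamma\in\Gamma(S)$ be the product of the Dehn twists about the components of its preimage in $E$. Thus $K(S)$ is generated by the $\tau_\gamma$ with $\gamma$ null.

Deleting discs around the marked points turns a cover of a smooth curve into a $G$-surface, and the lifts $\tilde p_i$ identify its boundary bundle with a standard one determined by $\ell$. In this way, components of $\Mbar^G_{g,n}(\ell)$ correspond to genus $g$ $G$-surfaces with that boundary, up to isomorphism rel boundary.

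\begin{prop}\label{pi1}
If the component $Z$ corresponds to $S$, then $\pi_1(Z)$ is the quotient of $\Gamma(S)$ by the subgroup generated by the $\tau_\gamma$, for all simple closed curves $\gamma$.
\end{prop}

\begin{proof}
Let $Z^\circ\subset Z$ be the locus of smooth covers. By Teichm\"uller theory, $\pi_1(Z^\circ)$ is the group of equivariant mapping classes of the closed branched cover which fix the $\tilde p_i$. This is the quotient of $\Gamma(S)$ by the full rotations about the $\tilde p_i$, which are the $\tau_\gamma$ for $\gamma$ parallel to the boundary. As $Z$ is smooth, $\pi_1(Z)$ is the quotient of $\pi_1(Z^\circ)$ by the meridians of $Z\sm Z^\circ$. By the local equation $zw=t$, the meridian corresponding to pinching $\gamma$ is $\tau_\gamma^{\pm1}$, and every essential nonperipheral curve can be pinched.
\end{proof}

\begin{ex}\label{infinite}
Take $G=\Z/5$, $g=0$ and $\ell=(1,1,1,2,0,\dots,0)$. Forgetting the unramified points maps $\Gamma(S)$ onto a finite index subgroup of $\pi_1(\mathcal M_{0,4})$. Each $\tau_\gamma$ maps to the identity or to the fifth power of a twist. So $\pi_1(Z)$ surjects onto a finite index subgroup of the $(5,5,5)$ triangle group, and is infinite.
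\end{ex}

\begin{remark}
The factor $|H_2(G)|$ in Theorem \ref{A} matters even for abelian $G$, although it is absent from the description of genus zero components quoted in \cite{CKT}. For example, let $a,b$ generate $(\Z/2)^2$. There is one cover of $\mathbb P^1$ with monodromies $(a,b,a+b)$, and $G$ acts freely on its eight pointings. Hence $\Mbar^G_{0,3}(a,b,a+b)$ has two points.
\end{remark}

\section{The bordism invariant}\label{bordism}

\begin{lemma}\label{MU}
There is an exact sequence $0\to H_1(G)\to MU_3(BG)\to H_3(G)\to0$, in which $x$ maps to $\mathbb{CP}^1\times S^1$ with monodromy $x$. If $|H_1(G)|$ is odd, then \eqref{odd} holds.
\end{lemma}

\begin{proof}
The groups $MU_0,\dots,MU_3$ are $\Z,0,\Z,0$. In the Atiyah--Hirzebruch spectral sequence, the only differential to consider is $H_4(G)\to H_1(G)$. It vanishes by naturality, because maps to finite cyclic groups separate the elements of $H_1(G)$, and cyclic groups have $H_4=0$.

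The Poincar\'e dual of $c_1$ defines a map $MU_3(BG)\to H_1(G)$, which is multiplication by $2$ on $H_1(G)$. It therefore splits the sequence when $|H_1(G)|$ is odd. Finally, $c_1(L_x)=0$, and the fundamental class of $L_x$ generates $H_3(\langle x\rangle)$.
\end{proof}

\begin{ex}
The Sylow subgroups of $A_5$ are cyclic or $(\Z/2)^2$, and $H_3((\Z/2)^2)$ is generated by classes from the three subgroups of order two. So $\Pi(A_5)=0$. For $G=SL_2(\F_5)$, the manifold $S^3/G$ generates $H_3(G)=\Z/120$. The maximal cyclic subgroups have indices $30$, $20$ and $12$, so $\Pi(G)=\Z/2$.
\end{ex}

Let $f\in\Gamma(S)$. Embed $S$ in a closed $G$-surface $\widehat S$, such as its double, and extend $f$ by the identity. The mapping torus $Y_f$ of the induced diffeomorphism of $\widehat\Sigma$ carries a $G$-bundle. The oriented plane field tangent to the fibers gives it a stable complex structure. Define $\mu(f):=[Y_f]$.

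\begin{prop}\label{mu}
The map $\mu$ is a well-defined homomorphism, compatible with embeddings of $G$-surfaces. If $\gamma$ has monodromy $x$, then $\mu(\tau_\gamma)=\pm[L_x]$. In particular, $\mu$ vanishes on $K(S)$.
\end{prop}

\begin{proof}
Let $W=\widehat\Sigma\sm\Sigma$. Attach $W\times D^2$ to $Y_f\times[0,1]$ along $W\times S^1\times\{1\}$. The result is a bordism over $BG$ whose tangent bundle is a sum of two oriented plane bundles. Its other end is the open book with page $\Sigma$ and monodromy $f$, with structures depending only on $(S,f)$. So $\mu(f)$ is independent of $\widehat S$, and compatibility with embeddings follows. A surface bundle over a pair of pants shows that $\mu$ is a homomorphism.

To compute $\mu(\tau_\gamma)$, we may embed an annulus around $\gamma$ as an essential annulus in a closed $G$-surface of genus at least two. Pinching it gives a family of admissible covers over a disc. The total space is a smooth complex surface, on which $G$ acts freely except at one orbit of nodes. There the stabilizer acts through $\mu_r\subset SU(2)$. Removing balls around these nodes and dividing by $G$ gives a bordism between $Y_{\tau_\gamma^{\pm1}}$ and $L_x\cong L_{x^{-1}}$. For $x=1$, this class comes from $MU_3=0$.
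\end{proof}

\begin{lemma}\label{onto}
The group $MU_3(BG)$ is generated by the values of $\mu$ on planar $G$-surfaces with nonempty boundary.
\end{lemma}

\begin{proof}
Every class in $H_3(G)$ is represented by a closed connected oriented $3$-manifold with a $G$-bundle, and every such manifold is an open book with planar pages \cite[\S10.K]{Rol}. So it remains to realize the subgroup $H_1(G)$. The definition of $\mu$ makes sense for any discrete group, and by naturality we may work with the group $\Z$. We have $MU_3(S^1)=\Z$, and the number $\langle c_1\cup a,[Y]\rangle$ equals $2$ on the generator $\mathbb{CP}^1\times S^1$. Here $a\in H^1(Y;\Z)$ classifies the bundle.

Let $\Sigma\subset\mathbb R^2$ be a disc with two holes, with counterclockwise inner boundary curves $e_1,e_2$ and outer boundary $e_0$. Take $a(e_1)=a(e_2)=1$, and let $f=T_{e_1}^2T_{e_2}^2T_{e_0}^{-1}$, where $T$ denotes a Dehn twist. This changes the homology class of an arc from $e_0$ to either hole by $\pm(e_1-e_2)$, so it preserves transports.

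Extend the constant vector field on $\Sigma$ to $\widehat\Sigma$. The class dual to $c_1(Y_f)$ is a sum of circles $\{w\}\times S^1$ with $w\in W$, on which $a$ vanishes, and a class $c(f)\in H_1(\Sigma)$ measuring how $f$ changes winding numbers of arcs. A counterclockwise simple curve $\gamma$ has winding number one, so $c(T_\gamma)=\epsilon[\gamma]$ for a universal sign $\epsilon$. Since $\Mod(\Sigma)$ acts trivially on $H_1(\Sigma)$, the map $c$ is additive. Thus $c(f)=\epsilon(e_1+e_2)$ and $a(c(f))=\pm2$, so $\mu(f)$ is a generator.
\end{proof}

\section{Rich subsurfaces and generation}\label{arcs}

Our goal in this section is to show that $P(S_0)\to P(S)$ is surjective whenever $S_0$ is sufficiently rich. ``Sufficiently rich'' always means $N$-rich for an $N$ depending only on $G$ and on any other stated data. The main theorems are classical for the trivial group, so from now on $G\neq1$. We refer to boundary components as \emph{holes}, and use the standard facts on mapping class groups in \cite{FM}.

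\begin{lemma}\label{monotone}
If $S$ contains an $(m+3)N$-rich subsurface $S_0$, then $S$ is $N$-rich.
\end{lemma}

\begin{proof}
Clearly $S$ is full, and we may assume that its genus is less than $N$. Then all but at most $2N$ boundary curves of $S_0$ cut off a planar piece of $S$ on the side away from $S_0$. Fewer than $mN$ holes of $S$ lie in classes occurring fewer than $N$ times. Hence any class occurring $(m+3)N$ times on $\partial S_0$ lies in the subgroup generated by the classes occurring at least $N$ times on $\partial S$.
\end{proof}

\subsection{Spare summands}
Let $S$ be $N$-rich with nonempty boundary. Fix an interval $J$ in a boundary component $\partial_0$, a trivialization of $E|_J$, and possibly a second boundary component $\partial_1$. A \emph{summand} is a subsurface $D$ which is cut off by a separating arc with both ends in $J$, and which contains neither $\partial_0\sm J$ nor $\partial_1$. It is \emph{spare} if its complement $S\sm D$ is full.

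We fix one of the two reasons for $S$ to be rich. In the \emph{handle case}, the genus is at least $N$, and a summand has \emph{size} $M$ if it has genus $M$ and contains no holes of $S$. In the \emph{hole case}, we fix a generating set of classes, each occurring at least $N$ times. A summand then has size $M$ if it is planar and its holes consist of exactly $M$ from each of these classes. ``Size at most $M$'' is defined likewise. The complement of a spare summand of size at most $M$ is $(N-M)$-rich.

\begin{lemma}\label{spare}
Suppose that $N\ge M+2m+2$. Then spare summands of size $M$ exist. Any two are joined by a sequence of spare summands of size $M$ in which consecutive terms lie, up to isotopy, in a common spare summand of size at most $2M$.
\end{lemma}

\begin{proof}
Model $\Sigma$ on a rectangle with top edge $J$, containing a horizontal row of \emph{sites}, each a hole or a handle. A \emph{chart} is an identification of the model with $\Sigma$, fixed on the boundary. Charts form a torsor under $\Mod(\Sigma)$. For a set $I$ of sites other than $\partial_1$, let $D_I$ be the summand obtained by joining these sites to the top edge by vertical strips. By the classification of surfaces, every summand is of this form in some chart.

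Base the fundamental group at the bottom edge. It is the free product of one group $F_i$ for each site, and $\pi_1(\Sigma\sm D_I)$ is the free product of the $F_i$ with $i\notin I$. Call a set of sites \emph{generating} if the images of its groups $F_i$ generate $G$. Every generating set contains one with at most $m$ elements, and $D_I$ is spare exactly when $I$ avoids a generating set. Our bound on $N$ lets us choose $D_I$ of size $M$ with $I$ avoiding any given $2m$ sites. This proves existence.

Let $D_{I_1}$ and $D_{I_2}$ be spare of size $M$ in the same chart, with $I_1,I_2$ avoiding generating sets $Q_1,Q_2$ of at most $m$ sites. Choose $D_I$ of size $M$ with $I$ avoiding $Q_1\cup Q_2$. Then $D_{I\cup I_1}$ and $D_{I\cup I_2}$ are spare, so $D_{I_1},D_I,D_{I_2}$ is a sequence as required.

By Lickorish's theorem and the Birman exact sequence, $\Mod(\Sigma)$ is generated by elements supported on subsurfaces obtained by joining at most two sites to the \emph{bottom} edge. If two charts differ by such a generator, choose $I$ avoiding those sites and a generating set. Then $D_I$ is the same spare summand in both charts.
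\end{proof}

\subsection{Tethers and fans}
Let $B\subset\Sigma$ be a disjoint union of subsurfaces, missing $\partial_0$, whose frontier consists of null curves $z_1,\dots,z_l$. Suppose that $\Sigma\sm B$ is connected. Let $\overline S$ be the $G$-surface obtained from $S\sm B$ by capping the $z_i$ with discs. Fix distinct points $p_1,\dots,p_l$ in order along $J$, and a point on each $z_i$. A \emph{tethering} is a system of disjoint arcs in $\Sigma\sm B$, the $i$th joining $p_i$ to the point on $z_i$.

If $S\sm B$ is full, there are tetherings with any prescribed transports. Indeed, pushing the $i$th disc around a loop in $\overline\Sigma$ changes the $i$th transport by the monodromy of the loop, and leaves the others unchanged.

A \emph{fan} is a sequence of simple loops based at a point of $J$, otherwise disjoint, and arranged there like the standard generators of the fundamental group of a disc with holes. Its \emph{word} is the sequence of their monodromies. Deleting a loop, or replacing adjacent loops by their product, yields another fan.

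\begin{lemma}\label{fan}
Let $u\in G^k$, and let $D$ be a summand of size $M=km^3$. There exist $B\subset D$ as above and a list of transports with the following property. For every tethering $\theta$ with these transports, a regular neighborhood of $B\cup\theta\cup[p_1,p_l]$ is a summand of size at most $M$ containing a fan with word $u$.
\end{lemma}

\begin{proof}
In the hole case, write each letter of $u$ as a nonempty product of at most $m$ conjugates of monodromies of holes of $D$. Arrange the holes of $D$ in a row, sorted by class. Among any $m^2$ consecutive holes in one class, $m$ have the same monodromy $y$. Joining them gives a disc with $m$ holes whose outer boundary is null, since $y^m=1$. Let $B$ consist of disjoint discs of this kind, one for each factor of each letter. The transport along a tether can be prescribed so as to conjugate $y$ to the desired factor. Now take a loop around one hole in each disc, and multiply adjacent loops.

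In the handle case, any $m$ handles contain a fan $a_1,\dots,a_m$ of homologically independent loops. Two of the products $1,a_1,a_1a_2,\dots,a_1\cdots a_m$ have the same monodromy. So some $a_{i+1}\cdots a_j$ is a nonseparating null curve. Let $B$ consist of annuli around $k$ such curves, in disjoint groups of handles, and number the two sides of each annulus consecutively. The two tethers of an annulus, joined across it, form a loop. Its monodromy can be prescribed freely, and these loops form a fan.
\end{proof}

\begin{lemma}\label{rich}
\leavevmode
\begin{enumerate}
\item Given $u\in G^k$, every sufficiently rich $S$ with boundary has a spare summand of size at most $km^3$ containing a fan with word $u$.
\item Any given planar $G$-surface with boundary embeds in every sufficiently rich $S$.
\item If $S$ is sufficiently rich and has boundary, the kernel of the monodromy $\pi_1(\Sigma)\to G$ is normally generated by null curves.
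\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{fan} to a spare summand $D$ from Lemma \ref{spare}. The complement of the resulting summand is isomorphic to $\overline S$, which contains $S\sm D$ and so is full. Part (2) follows by taking a neighborhood of a fan, after removing a disc if $S$ is closed.

For (3), let $u$ be the concatenation of all triples $(x,y,(xy)^{-1})$. Applying (1) twice, write $\Sigma$ as a boundary connected sum $\Sigma'\natural R_1\natural R_2$, where each $R_i$ contains a fan with word $u$. Let $\bar\pi$ be the quotient of $\pi_1(\Sigma)$ by all null curves. The group $\pi_1(\Sigma)$ is generated by simple loops $\delta$, each lying in one of the three pieces. For each such $\delta$ there is a loop $\delta'$ of a fan in a different piece such that $\delta^{\pm1}\delta'$ is a null curve. So $\bar\pi$ is generated by the loops of the combined fan, with word $uu$.

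Two loops of this fan with inverse monodromies are inverse in $\bar\pi$. By comparison with a third loop, all loops with monodromy $x$ therefore have the same class $\bar x$. The triples give $\bar x\,\bar y=\overline{xy}$. Thus $x\mapsto\bar x$ is a surjective homomorphism splitting $\bar\pi\to G$, and $\bar\pi=G$.
\end{proof}

\begin{lemma}\label{push}
If $\overline S$ is sufficiently rich, any two tetherings with the same transports lie in the same $K(S\sm B)$-orbit.
\end{lemma}

\begin{proof}
Any two tetherings differ by an element $f$ of the kernel of $\Mod(\Sigma\sm B)\to\Mod(\overline\Sigma)$, as one sees by pulling the discs along the tethers toward $J$. Equality of transports implies that $f\in\Gamma(S\sm B)$. We prove by induction on $l$ that the kernel of $\Gamma(S\sm B)\to\Gamma(\overline S)$ lies in $K(S\sm B)$.

Let $S'$ be obtained by capping only $z_l$. It inherits the conclusion of Lemma \ref{rich}(3) from $\overline S$, because the other $z_i$ are null. The map $K(S\sm B)\to K(S')$ is onto, so by induction we may assume that $f$ is trivial in $\Gamma(S')$. By the Birman exact sequence, $f$ pushes the last disc along a loop $\lambda$ in $\Sigma'$, up to a twist about $z_l$. Since $f$ preserves transports, $\lambda$ has trivial monodromy. It is therefore a product of conjugates of simple null loops.

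The push along a simple null loop is a product of twists about $z_l$ and the two adjacent parallel curves, all of which are null. Any push takes null curves to null curves, since it preserves free homotopy classes in $\Sigma'$. Hence $f\in K(S\sm B)$.
\end{proof}

\subsection{Arcs}
Fix distinct points $p,q\in\partial\Sigma$. An \emph{arc} will now mean an embedded arc from $p$ to $q$, up to isotopy. It is \emph{redundant} if cutting along it leaves a connected, full $G$-surface. Write $\alpha\sim\beta$ if $\alpha$ and $\beta$ lie in the same $K(S)$-orbit. We take $J$ just to the right of $p$, and take $\partial_1$ to be the component containing $q$ if this is not $\partial_0$.

Write $\alpha\prec\beta$ if the arcs have disjoint interiors, and $\alpha$ leaves $p$ on the left of $\beta$ but arrives at $q$ on its right. These are the disordered pairs of \cite{HVW}. A neighborhood of $\alpha\cup\beta$ is then an annulus with $p$ and $q$ on opposite sides, and a twist about its core takes $\alpha$ to $\beta$. Hence
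\begin{equation}\label{move}
\text{if $\alpha\prec\beta$ and their transports agree, then $\alpha\sim\beta$.}
\end{equation}

\begin{lemma}\label{chain}
On any surface, each nonseparating arc $\alpha$ satisfies $\alpha\prec\beta$ for some nonseparating $\beta$. Any two nonseparating arcs are joined by a sequence of nonseparating arcs in which consecutive terms are related by $\prec$ or $\succ$.
\end{lemma}

\begin{proof}
If $\gamma$ crosses $\alpha$ once, the right-handed twist satisfies $T_\gamma^{-1}\alpha\prec\alpha\prec T_\gamma\alpha$. This proves the first claim. The mapping class group acts transitively on nonseparating arcs. So it suffices to know that it is generated by twists about curves meeting one such arc $\alpha$ at most once.

Suppose that $p$ and $q$ are on different holes. By the Birman exact sequence, the group is generated by twists disjoint from $\alpha$, the twist about the hole containing $q$, and pushes of that hole along simple loops disjoint from $\alpha$. This gives the claim. Suppose instead that $p$ and $q$ are on the same hole. If there are no other holes, use the Humphries generators, with $\alpha$ crossing only the last curve of the chain. Then add the other holes by the Birman exact sequence, pushing them along simple loops which cross $\alpha$ at most once.
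\end{proof}

Fix a word $u_0=(x_1,\dots,x_m)$ with product $1$ whose partial products run through $G$.

\begin{lemma}\label{reservoir}
Let $R$ be a summand containing a fan with word $u_0u_0u_0$.
\begin{enumerate}
\item If $\Sigma\sm R$ contains a nonseparating arc, then $S$ contains redundant arcs with every transport.
\item If $\alpha,\alpha'$ are nonseparating arcs in $\Sigma\sm R$ with the same transport, then $\alpha\sim\alpha'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A neighborhood of the fan is a disc with a row of $3m$ holes, which we place along the boundary just to the right of $p$. Let $\beta$ be a nonseparating arc in $\Sigma\sm R$. For $0\le j\le3m$, let $\beta(j)$ leave $p$, pass through the row with exactly $j$ holes on its left, and then follow $\beta$. Thus $\beta(0)=\beta$, and the transport of $\beta(j)$ differs from that of $\beta$ by the $j$th partial product.

Fix a transport $t$. For each $a\in\{0,1,2\}$, there is a unique $j\in[am,(a+1)m)$ such that $\beta(j)$ has transport $t$. Call this arc $\beta^a$. The arc $\beta^1$ is nonseparating, and its complement contains a disc around the first $m$ holes, whose monodromies generate $G$. This proves (1).

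If $\beta\prec\delta$ in $\Sigma\sm R$, then $\beta^a\prec\delta^b$ whenever $a<b$. So \eqref{move} gives
\[\delta^1\sim\beta^0\sim\delta^2\sim\beta^1.\]
By Lemma \ref{chain}, it follows that $\beta^0\sim\beta^1$ for every $\beta$, and that all the arcs $\beta^1$ are equivalent. Taking $t$ to be the common transport of $\alpha$ and $\alpha'$, we obtain $\alpha=\alpha^0\sim(\alpha')^0=\alpha'$.
\end{proof}

\begin{prop}\label{transitive}
Let $S$ be sufficiently rich, with positive genus if $p$ and $q$ lie on the same hole. For every transport $t$, the redundant arcs with transport $t$ form a single nonempty $K(S)$-orbit.
\end{prop}

\begin{proof}
Existence follows from Lemmas \ref{rich}(1) and \ref{reservoir}(1). Let $M=3m^4$. For a summand $D$, let $\Arc(D)$ be the set of arcs with transport $t$ which lie in $S\sm D$ and are redundant there.

First, if $D$ is spare of size $M$, then any $\alpha,\alpha'\in\Arc(D)$ are equivalent. To see this, choose $B\subset D$ and transports as in Lemma \ref{fan}, for the word $u_0u_0u_0$. The complement of $B\cup\alpha$ is full, so there is a tethering $\theta$ with these transports which is disjoint from $\alpha$. Choose $\theta'$ similarly for $\alpha'$. By Lemma \ref{push}, after applying an element of $K(S)$ to $\alpha'$ we may assume that $\theta'=\theta$. Now both arcs avoid the summand produced by Lemma \ref{fan}, and Lemma \ref{reservoir}(2) applies.

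Second, suppose that $D$ lies in a spare summand $D'$ of size at most $2M$. Then $\Arc(D')\subset\Arc(D)$, and $\Arc(D')$ is nonempty by the existence statement for $S\sm D'$. By Lemma \ref{spare}, all the sets $\Arc(D)$, for $D$ spare of size $M$, therefore lie in one orbit.

Finally, every redundant arc $\alpha$ with transport $t$ belongs to one of these sets. Indeed, apply Lemma \ref{spare} to $S$ cut along $\alpha$, taking for $\partial_1$ the second new boundary component if there is one.
\end{proof}

\begin{thm}\label{surjective}
There is an integer $N_0$ such that $P(S_0)\to P(S)$ is surjective for every embedding $S_0\subset S$ with $S_0$ an $N_0$-rich $G$-surface.
\end{thm}

\begin{proof}
The surface $S$ is obtained from $S_0$ by attaching $1$-handles and discs. By Lemma \ref{monotone}, all intermediate surfaces are sufficiently rich, so we may consider a single attachment. Let $f\in\Gamma(S)$.

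If a disc is attached, then since $E$ is connected, $f$ can be equivariantly isotoped to fix one lift of the disc pointwise. It then fixes all lifts, so it comes from $\Gamma(S_0)$. If a $1$-handle with cocore $\alpha$ is attached, then $\alpha$ and $f(\alpha)$ are redundant and have the same transport. By Proposition \ref{transitive}, $kf$ fixes $\alpha$ for some $k\in K(S)$. Hence $kf$ comes from $\Gamma(S_0)$.
\end{proof}

\section{The stable planar group}\label{planar}

\subsection{Words and ribbon braids}
Let $X=G\times G$. For $a=(x,h)\in X$, call $x$ the \emph{label} of $a$, and set
\[a\cdot k=(x,hk),\qquad \partial a=h^{-1}xh,\qquad a^b=a\cdot\partial b.\]
The last operation makes $X$ a rack. A word $w=a_1\cdots a_n$ in $X$ describes a $G$-bundle on a disc with a row of $n$ holes, together with a lift of a base point on each boundary component. Here $x_i$ is the monodromy at the $i$th lift, and $h_i$ records the transport to it from the outer boundary. Call this $G$-surface $S_w$.

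The ribbon braid group $RB_n=\Z^n\rtimes B_n$ is the mapping class group of this surface in which the parameterized holes may be permuted. It acts on $X^n$. A half twist acts by $\sigma(a,b)=(b,a^b)$, and a twist $t_i$ of the $i$th ribbon acts by $a_i\mapsto a_i^{a_i}$. Let $\tG(w)$ be the stabilizer of $w$. Its subgroup of pure ribbon braids is $\Gamma(S_w)$. We will use the elements
\[s_a:=t_2^{-1}\sigma\in\tG(aa).\]

A word is \emph{null} if $\partial a_1\cdots\partial a_n=1$. If $v$ is null, passing $w$ under $v$ is a braid taking $wv$ to $vw$. Each $a^m$, meaning $m$ copies of $a$, is null. Let $U$ be the concatenation of the $a^m$ over all $a\in X$. The word $a_1\cdots a_na_n^{m-1}\cdots a_1^{m-1}$ is braid equivalent to $a_1^m\cdots a_n^m$. So every word is an initial segment of a word which is braid equivalent to some $U^k$. In particular, every planar $G$-surface with boundary embeds in some $S_{U^k}$.

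Adding copies of $U$ on the right, define
\[\tG_\infty=\varinjlim\tG(U^k),\qquad K_\infty=\varinjlim K(S_{U^k}),\qquad P_\infty=\varinjlim P(S_{U^k}),\qquad \tP_\infty=\tG_\infty/K_\infty .\]

Let $A$ be obtained from $BG$ by attaching a $2$-cell along each $x\in G$. It is simply connected, $H_3(A)=H_3(G)$, and there is an exact sequence
\begin{equation}\label{pi2}
0\to H_2(G)\to\pi_2(A)\xrightarrow{\ d\ }\Z^G\to H_1(G)\to0.
\end{equation}
Filling each hole of $S_w$ by the cell given by its label defines a map $(D^2,S^1)\to(A,BG)$, with class $\langle w\rangle$. By Whitehead's theorem on free crossed modules \cite{Wh1},
\begin{equation}\label{crossed}
\pi_2(A,BG)=\langle\, X\mid ab=b\,a^b\,\rangle ,
\end{equation}
and $\pi_2(A)$ is the kernel of $\partial$ on this group. The elements $a^m$ are central, so every element of $\pi_2(A)$ is a difference $\langle v'\rangle-\langle v\rangle$ with $v,v'$ null words. The vector $d\langle v\rangle$ counts the labels of $v$.

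An element $f\in\tG(w)$ defines a loop of maps $D^2\to A$ rel boundary, by moving the holes along $f$. This gives a homomorphism $\kappa\colon\tG(w)\to\pi_3(A)$. Counting the ribbon twists on the strands with each label gives a homomorphism $\fr\colon\tG(w)\to\Z^G$. Both are unchanged by adding letters and by conjugating by a ribbon braid.

\subsection{The stable abelianization}
The rack space $BX$ is a cubical complex with one $n$-cube for each element of $X^n$. The square $(a,b)$ identifies the paths $ab$ and $b\,a^b$, and the $3$-cubes express the braid relation. We need the following case of the Classification Theorem of \cite{FRS}. A \emph{coloring} of a framed link, or of a cobordism, is a homomorphism from its fundamental rack to $X$.

\begin{thm}[Fenn--Rourke--Sanderson]\label{FRS}
Assigning a square to each crossing of a diagram gives a bijection from cobordism classes of $X$-colored framed links in $\mathbb R^3$ to $\pi_2(BX)$.
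\end{thm}

For our $X$, a coloring amounts to a label on each component, a based $G$-bundle on the complement, and a section over the framed push-off of each component at which the meridian has the label as its monodromy. These are exactly the data of a map to $A$ which is transverse to the centers of the $2$-cells. So the Pontryagin--Thom construction identifies the cobordism group with $\pi_3(A)$. Under this identification, $\kappa(f)$ is the class of the closure of $f$.

\begin{prop}\label{abelianization}
The map $(\kappa,\fr)\colon H_1(\tG_\infty)\to\pi_3(A)\oplus\Z^G$ is injective.
\end{prop}

\begin{proof}
Let $\mathbf R$ be the classifying space of the groupoid of words and ribbon braids. It is a topological monoid under concatenation. Left and right multiplication by $U$ are homotopic, and every element of $\pi_0\mathbf R$ divides a power of $U$. So the localization of $H_*(\mathbf R)$ at $\pi_0\mathbf R$ is the ring of fractions $H_*(\mathbf R)[U^{-1}]$. The group completion theorem \cite{MS} identifies this ring with $H_*(\Omega B\mathbf R)$. In particular, $H_1(\tG_\infty)=\pi_1(\Omega B\mathbf R)$.

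Each $f\in\tG(w)$ is a loop in $\mathbf R$. Translating it on the right to the identity component of $\Omega B\mathbf R$ gives a class $[w,f]\in H_1(\tG_\infty)$. This class is additive in $f$. It is unchanged by conjugating by a ribbon braid, and by adding letters on the right. Hence $(\kappa,\fr)$ takes the same value on $[w,f]$ as on $f$. Passing a letter under $w$ shows that we may also add letters on the left. Passing $w$ under a letter then shows that $[w\cdot k,f]=[w,f]$ for all $k\in G$. Thus $[aa,s_a]$ depends only on the label $x$ of $a$. We denote it by $[s_x]$.

We claim that every class can be written as
\begin{equation}\label{markov}
[w,f]=[w',f']+\sum_{x\in G}n_x[s_x],
\end{equation}
where $f'$ is an ordinary braid. Each cycle of the permutation of $f$ has a total number of ribbon twists. Conjugate so that the last strand belongs to a given cycle, and let $a$ be the last letter. Append another $a$, and multiply by $s_a^{\pm1}$ on the last two strands. The new strand joins the cycle, whose total twist changes by $\mp1$. By repeating this we make every total twist zero. The resulting ribbon braid is conjugate to an ordinary braid by a product of ribbon twists. This proves \eqref{markov}.

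Now suppose that $\kappa(f)=0$ and $\fr(f)=0$. Applying $\fr$ to \eqref{markov} shows that every $n_x$ vanishes, so we may assume that $f$ is an ordinary braid. Define a map from the $3$-skeleton of $BX$ to $B\mathbf R$ as follows. Send the edge $a$ to the loop determined by the word $a$, and the square $(a,b)$ to the homotopy determined by $\sigma\colon ab\to b\,a^b$. The braid relation lets us extend over the $3$-cubes. The crossings of $f$ define a self-homotopy of the loop $w$ in $BX$. The resulting element of $\pi_2(BX)$ is the class of the closure of $f$, and it maps to $[w,f]\in\pi_2(B\mathbf R)$. It vanishes by Theorem \ref{FRS}, because $\kappa(f)=0$.
\end{proof}

\subsection{Dividing by null twists}

\begin{lemma}\label{count}
We have $|H_1(\tP_\infty)|\le 2^m\,|H_1(G)|\,|H_3(G)|$.
\end{lemma}

\begin{proof}
Let $L$ be the image of $K_\infty$ in $\pi_3(A)\oplus\Z^G$. By Proposition \ref{abelianization}, it suffices to bound the index of $L$.

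Let $v$ be a null word. The twist about the outer boundary of $S_v$ is the full twist of $v$, in which each ribbon also twists once. The corresponding loop of maps is a full rotation of the sphere representing $\langle v\rangle$. Its class in $\pi_3(A)$ is $\pm\langle v\rangle\circ\eta$, where $\eta\colon S^3\to S^2$ is the Hopf map and the sign is universal. After changing the signs of $\kappa$ and $\fr$ if necessary, $L$ therefore contains
\[Q(y):=(y\circ\eta,\ dy)\]
whenever $y\in\pi_2(A)$ is the class of a null word.

We have $Q(y+y')=Q(y)+Q(y')+([y,y'],0)$, where the bracket is the Whitehead product. Classes of null words are closed under addition and generate $\pi_2(A)$. By bilinearity, $L$ contains $([y,y'],0)$ for all $y,y'$. So $Q$ is a homomorphism modulo $L$, and $Q(y)\in L$ for all $y$. Since $(-y)\circ\eta=y\circ\eta$, we also get
\[(0,2\,dy)=Q(y)-Q(-y)\in L .\]
By \eqref{pi2}, the image of $\Z^G$ modulo $L$ thus has order at most $2^m|H_1(G)|$. The quotient by this image is a quotient of $\pi_3(A)/\langle y\circ\eta : y\in\pi_2(A)\rangle$. Whitehead's exact sequence \cite{Wh2} identifies the latter group with $H_3(A)=H_3(G)$.
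\end{proof}

It remains to pass from unordered holes to ordered ones.

\begin{lemma}\label{swap}
Let $S_w$ be sufficiently rich. Every transposition of two holes with the same label is induced by an element of $\tG(w)$. Two disjoint transpositions of this kind are induced by commuting elements.
\end{lemma}

\begin{proof}
The surface $S_{aa}$ is a neighborhood of two holes and an arc between them with a certain transport. By Proposition \ref{transitive}, any two holes of $S_w$ with the label of $a$ are joined by a redundant arc with that transport. This embeds $S_{aa}$ in $S_w$, and $s_a$ exchanges the two holes. A second such arc can be chosen in the complement of the first.
\end{proof}

\begin{thm}\label{stable}
The map $\mu\colon P_\infty\to MU_3(BG)$ is an isomorphism.
\end{thm}

\begin{proof}
Let $\mathfrak S$ be the product of $m$ copies of the finitary infinite symmetric group, one for each label. Lemma \ref{swap} gives an extension
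\[1\to P_\infty\to\tP_\infty\to\mathfrak S\to1.\]
It is central. Indeed, let $f\in\tG(U^j)$. By Theorem \ref{surjective}, any element of $P_\infty$ has a representative supported on the last $k$ copies of $U$ in $U^{j+k}$, for some large $k$. This representative commutes with $f$.

The five-term exact sequence now reads
\[H_2(\mathfrak S)\to P_\infty\to H_1(\tP_\infty)\to(\Z/2)^m\to0.\]
By Schur's computation of the multiplier of the symmetric group and the K\"unneth formula, $H_2(\mathfrak S)$ is generated by the tori defined by pairs of disjoint transpositions. The first map sends such a torus to the commutator of lifts, which is trivial by Lemma \ref{swap}. Lemmas \ref{count} and \ref{MU} therefore give
\[|P_\infty|\le|H_1(G)|\,|H_3(G)|=|MU_3(BG)|.\]
Since $\mu$ is surjective by Lemma \ref{onto}, it is an isomorphism.
\end{proof}

\section{Fundamental groups}\label{proofs}

\begin{proof}[Proof of Theorem \ref{B}]
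Choose $j$ so that $S_0=S_{U^j}$ is $N_0$-rich. By Theorems \ref{surjective} and \ref{stable}, the map $\mu\colon\Gamma(S_0)\to MU_3(BG)$ is surjective, and its kernel $\Lambda$ has trivial image in $P_\infty$. The group $\Lambda$ has finite index in a finitely generated group, so it is finitely generated. Hence it already has trivial image in $P(S_{U^k})$ for some $k\ge j$.

By Lemma \ref{rich}(2), every sufficiently rich $S$ contains $S_{U^k}$. For such $S$, the map $\Gamma(S_0)/\Lambda\to P(S)$ is defined, and it is surjective by Theorem \ref{surjective}. Its composite with $\mu\colon P(S)\to MU_3(BG)$ is an isomorphism. So both maps are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In a sufficiently rich $G$-surface, every element of $G$ is the monodromy of a simple closed curve, by Lemma \ref{rich}(2). The formula for $\pi_1(Z)$ now follows from Theorem \ref{B} and Propositions \ref{pi1} and \ref{mu}.

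To count components, let $S$ and $S'$ be sufficiently rich $G$-surfaces with the same genus and the same boundary bundle. If they are closed, remove a disc from each. Gluing $S'$ to $S$ with its orientation reversed gives a class $\delta(S,S')\in H_2(G)$. This class is additive in the pair, and is unchanged when the same $1$-handle is attached to both surfaces. We show that $S'\mapsto\delta(S,S')$ is a bijection on isomorphism classes rel boundary.

For surjectivity, write each element of $H_2(G)\subset\pi_2(A)$ as $\langle v'\rangle-\langle v\rangle$. The null words $v$ and $v'$ have the same label counts, and after braiding they have the same sequence of labels. Embed $S_{vU}$ in $S$, and replace it by $S_{v'U}$.

For injectivity, first note that $1$-handles can be cancelled. If two sufficiently rich surfaces become isomorphic after attaching the same $1$-handle, the isomorphism takes one cocore to a redundant arc with the same transport as the other cocore. By Proposition \ref{transitive}, we can modify it to match the cocores, and then cut along them.

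Now suppose that $\delta(S,S')=0$. Take the boundary connected sum of each surface with $S_{U^k}$, for large $k$; this amounts to attaching $1$-handles. By Proposition \ref{transitive}, we can cut both along $g$ successive redundant arcs with matching transports, obtaining planar surfaces $S_w$ and $S_{w'}$ with the same boundary bundle. Since $\delta$ vanishes, $\langle w\rangle=\langle w'\rangle$. By \eqref{crossed}, the group $\pi_2(A,BG)$ is obtained from the monoid of braid classes of words by inverting $U$. So $wU^j$ and $w'U^j$ are braid equivalent for large $j$. By Lemma \ref{swap}, they are related by a pure ribbon braid, that is, by an isomorphism rel boundary. Regluing along the arcs and cancelling the added $1$-handles gives $S\cong S'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The stack $Z'$ has a finite \'etale cover by a component $Z$ as in Theorem \ref{A}, so $\pi_1(Z')$ is finite. This group surjects onto the fundamental group of the coarse space. The coarse space has quotient singularities, so a resolution has the same fundamental group \cite[Theorem 7.8]{Kol}. Finally, $\pi_1$ is a birational invariant of smooth projective varieties.
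\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Let $V$ be the $\F_p$-dual of $\F_{p^2}^3$, and let $\omega\in\wedge^3V$ be the form $\operatorname{Tr}\circ\det$. Let $W\subset\wedge^2V$ be the space of contractions of $\omega$. Every nonzero element of $W$ has rank four. Define $G=V\times(\wedge^2V/W)$, with product
\[(v,z)(v',z')=(v+v',\ z+z'+\tfrac12v\wedge v').\]
Commuting elements of $G$ have linearly dependent images in $V$. Triple cup products of classes in $H^1(V;\F_p)$ define a homomorphism $\nu\colon H_3(V)\to\wedge^3V$. It vanishes on manifolds whose monodromy in $V$ is cyclic, so it induces a homomorphism on $\Pi(G)$.

This homomorphism is nonzero. Choose a closed oriented $3$-manifold $Y$ with $H_1(Y)=\Z^6$ whose cup product form reduces to $\omega$, for example by zero surgery on a link with vanishing linking numbers and suitable triple linking numbers (cf.\ \cite{Sul}). The obstruction to lifting $\pi_1(Y)\to V$ to $G$ is the map $H_2(Y;\F_p)\to\wedge^2V/W$. It vanishes by Poincar\'e duality and the definition of $W$. So $\omega$ lies in the image of $\Pi(G)$.

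The cover of $Z$ defined by $\nu$ descends to an unramified cover of the coarse space, provided that $\nu$ kills the automorphism group of every point of $Z$. An automorphism is represented by a loop of smooth covers in a local orbifold chart. Some power of this loop lifts to the complement of coordinate hyperplanes in a polydisc, so its monodromy is a multitwist. By the Nielsen--Thurston classification, the mapping torus of the loop is a graph manifold. Cut it along tori into solid tori and pieces $F\times S^1$, with $F$ a compact oriented surface with boundary.

Each torus has cyclic monodromy in $V$, so it bounds a solid torus over which the $V$-bundle extends. Two such fillings differ by a manifold with cyclic fundamental group. Hence we may compute $\nu$ by filling in each piece separately, in any way, and adding the results. If a piece is a solid torus, or if its circle factor has nonzero monodromy in $V$, then its monodromy in $V$ is cyclic. Otherwise, we can fill it in to obtain $\partial(F\times D^2)$, which bounds over $BV$. In each case it contributes zero.
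\end{proof}

\section{Further questions}\label{questions}

\subsection{The stable range}
The constants in Section \ref{arcs} can be made explicit, but the integer $k$ in the proof of Theorem \ref{B} comes from a finite generation argument. How does the best $N(G)$ grow? Is it bounded by a power of $\log|G|$?

\subsection{Coarse spaces}
The fundamental group of the coarse space of $Z$ is the quotient of $\Pi(G)$ by the classes of certain graph manifolds. Can this quotient be described in terms of $G$, and does it depend on $g$? The groups in Corollary \ref{D} resemble those used by Saltman, Bogomolov and Peyre in counterexamples to Noether's problem. Is there a precise relation with unramified cohomology?

\subsection{Monodromy which is not rich}
Suppose that the frequently occurring classes generate a proper normal subgroup of $G$. Then the fundamental groups can be infinite, as in Example \ref{infinite}. Can they be described uniformly in $n$ by finitely many groups and gluing maps, in the spirit of \cite{CKT}?

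\end{document}
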